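# Dynamic programming across scales for quasiconvex envelopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quasiconvex envelope of an integrand is the macroscopic energy of a material that may form arbitrarily fine microstructure. Existing numerical schemes either converge to a different envelope or come without a general error bound. We prove that the envelope is computable. For every integrand satisfying standard $p$-growth, coercivity and Lipschitz bounds, in every dimension, it can be evaluated to accuracy $\varepsilon$ in time $\exp(\varepsilon^{-O(1)})$ and space $\varepsilon^{-O(1)}$. We also prove that finite element minimisation on a mesh of width $1/N$ has error $O((\log N)^{-\alpha})$, uniformly over such integrands. The method treats scale as time, reads a gradient field as a measure on paths, and optimises over these by dynamic programming.

**Résumé.** Nous montrons que l'enveloppe quasiconvexe d'un intégrande coercif, à croissance polynomiale et localement lipschitzien, se calcule à $\varepsilon$ près en temps $\exp(\varepsilon^{-O(1)})$. Nous établissons aussi une vitesse de convergence logarithmique et uniforme pour les éléments finis. La méthode repose sur une programmation dynamique où l'échelle joue le rôle du temps.

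## 1. Introduction

Non-convex energies $\int f(\nabla u)$ of vector-valued maps often have no minimiser, because finer oscillations keep lowering the energy. Relaxation replaces $f$ by its *quasiconvex envelope* [21, 10]. With $\Omega=(0,1)^d$, this is
$$
Qf(A)=\inf\Big\{\int_\Omega f(A+\nabla u)\,dx \;:\; u\in W^{1,\infty}_0(\Omega;\mathbb R^m)\Big\},\qquad A\in\mathbb R^{m\times d}. \tag{1.1}
$$
If $m=1$ or $d=1$, then $Qf$ is the convex envelope. Otherwise it is known only in special cases. For $m\ge3$ quasiconvexity admits no local characterisation [18], and its verification appears in Ball's list of open problems in elasticity [3].

The available numerical methods fall into three classes.

- Iterated lamination [17] computes the rank-one convex envelope, and error estimates are known [12, 5]. This envelope can lie strictly above $Qf$ [24].
- Convex programming computes the polyconvex envelope [6], which can lie strictly below $Qf$.
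- Finite element minimisation of (1.1) converges to $Qf$ from above. Rates are known for particular integrands whose optimal microstructure is understood [8, 9, 20].

None of these provides a stopping rule for a general integrand, since a much finer mesh might still reveal a better pattern. To our knowledge it has remained open whether any algorithm computes $Qf$ to a guaranteed accuracy, and whether finite elements converge at any explicit rate. We answer both questions positively.

Our plan resembles work of Duval and Tovey [13] on dynamic inverse problems. They minimise a convex energy over measures on curves by the Frank-Wolfe method. The linear oracle is then a non-convex minimisation over all curves. Its cost is a sum of terms involving consecutive times only, so on a (possibly random) mesh it becomes a dynamic program on a layered acyclic graph.

The envelope (1.1) is also a linear oracle, for the convex set of distributions of gradients [16]. We give it a time variable by blurring $A+\nabla u$ and gradually removing the blur. Each point $x$ then traces a path from $A$ to $A+\nabla u(x)$, so $u$ defines a measure on paths. Such martingale viewpoints go back to Burkholder [7]. The obstacle is that neighbouring scales interact, so the steps of a path cannot be chosen independently, and there is no bound on their number. We show that a suitable discretisation of time and space decouples the steps, with a total error that does not depend on how many there are.

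### 1.1. Motivating example

Let $K\subset\mathbb R^{m\times d}$ be a compact set of stress-free states of a crystal [4], and put
$$
f(B)=\operatorname{dist}(B,K)^2. \tag{1.2}
$$
The zero set of $Qf$ is the quasiconvex hull of $K$, which describes the macroscopic deformations attainable at zero energy [26, 22]. Even four matrices can force infinitely many scales. For the Tartar square with a small surface energy, the minimal energy decays more slowly than any power of the small parameter [23]. Algebraic rates should therefore not be expected in general. Our results apply to every $K$ and need no information about its hull.

### 1.2. Outline of the paper

Section 2 collects two finite element constructions. Section 3 states the main results, Theorems 3.1 and 3.2. It also proves the estimate behind them: a smooth function that passes the quasiconvexity test on one fixed mesh is nearly quasiconvex. In Section 4 we apply this estimate to a Bellman iteration and obtain the finite element rate. Section 5 gives the algorithm. Section 6 uses it as the oracle of a Frank-Wolfe method. The more routine proofs are in the appendices.

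### 1.3. Notation

**Norms.** We write $\mathbb M=\mathbb R^{m\times d}$, with the Frobenius norm $|\cdot|$. Integrals are over $\Omega$ unless stated otherwise, and "periodic" means $\mathbb Z^d$-periodic. The $L^2$, $L^1$ and $L^\infty$ norms on $\Omega$ are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$.

**Meshes.** Let $\mathcal K_N$ be the Kuhn triangulation with nodes $N^{-1}\mathbb Z^d$, in which each grid cube is divided into $d!$ simplices. It is invariant under translation by nodes, and $\mathcal K_{N'}$ refines $\mathcal K_N$ when $N$ divides $N'$. Let $X_N$ be the space of continuous maps $\bar\Omega\to\mathbb R^m$ that are affine on each simplex. Let $P_N\subset X_N$ consist of the periodic maps, and $S_N\subset P_N$ of those vanishing on $\partial\Omega$.

Each simplex has exactly one edge parallel to each axis. On that simplex, $\partial_j\varphi$ is the difference quotient of $\varphi\in X_N$ along the $j$-th such edge. In particular, the nodal interpolant $I_Nv$ of a $\lambda$-Lipschitz map satisfies
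$$
\|\nabla I_Nv\|_\infty\le\sqrt d\,\lambda,\qquad \|v-I_Nv\|_\infty\le \sqrt d\,\lambda/N. \tag{1.3}
$$

**Discrete envelopes.** We set
$$
Q_Nf(A)=\inf_{\varphi\in S_N}\int f(A+\nabla\varphi),\qquad T_Nf(A)=\inf_{\varphi\in P_N}\int f(A+\nabla\varphi).
$$
Thus $T_Nf\le Q_Nf\le f$ and $Qf\le Q_Nf$. A function $g$ is *quasiconvex* if $Qg=g$.

**Constants.** The letter $C$ denotes a constant that may change from line to line. It depends only on $m,d$ and, when the integrand $f$ of Section 3 is involved, on $p,L$. No constant is obtained by compactness, so all can be computed from these parameters.

## 2. Preliminary results

The first lemma is a finite element form of the Lipschitz truncation of Acerbi and Fusco [1]. See [26, 11] for related versions.

**Lemma 2.1.** *There is $c_0=c_0(m,d)\ge1$ with the following property. For every $u\in P_N$ and $t>0$ there is $u^t\in P_N$ such that*
$$
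\|\nabla u^t\|_\infty\le c_0t,\qquad |\{\nabla u^t\ne\nabla u\}|\le\frac{c_0}{t}\int_{\{|\nabla u|>t\}}|\nabla u|.
$$

Truncation will reduce our problem to the class
$$
\mathcal F=\{F\colon\mathbb M\to\mathbb R \;:\; F\text{ is 2-Lipschitz and } 1\le F(B)-|B|\le3\text{ for all }B\}.
$$
By Jensen's inequality $T_N$ maps $\mathcal F$ into itself, and by coercivity the infimum defining $T_NF$ is attained. The second lemma says that repeated applications of $T_N$ can be realised on a single finer mesh.

**Lemma 2.2.** *For $F\in\mathcal F$ and integers $N,n,k\ge1$,*
$$
T_{(Nn)^k}F\le(1+C/n)^k\,(T_N)^kF.
$$

Both lemmas are proved in Appendix A.

## 3. Core variational problem

Fix $1<p<\infty$ and $L\ge1$. We consider matrices with $|A|\le L$, and integrands such that, for all $B,B'\in\mathbb M$,
$$
|f(0)|\le L,\qquad f(B)\ge L^{-1}|B|^p-L,\qquad |f(B)-f(B')|\le L(1+|B|+|B'|)^{p-1}|B-B'|. \tag{H}
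$$

### 3.1. Convergence rate and computability

**Theorem 3.1.** *There are $C,\alpha>0$, depending only on $m,d,p,L$, such that for every $f$ satisfying (H), every $|A|\le L$ and every $N\ge2$,*
$$
0\le Q_Nf(A)-Qf(A)\le C(\log N)^{-\alpha}.
$$
*The upper bound is achieved by some $\varphi\in S_N$ with $\|\nabla\varphi\|_\infty\le C\log N$.*

For the algorithm, $A$ is rational and $f$ is given by an oracle that evaluates it at rational matrices to a requested accuracy. We suppress polynomial factors in the bit length of $A$.

**Theorem 3.2.** *There are $C,\beta>0$, depending only on $m,d,p,L$, and a deterministic algorithm with the following property. Given $f$ satisfying (H), $|A|\le L$ and $\varepsilon\in(0,1)$, it returns $Qf(A)$ with error at most $\varepsilon$. It uses at most $\exp(C\varepsilon^{-\beta})$ operations and oracle calls, and $C\varepsilon^{-\beta}$ bits of memory. Within the same time bound it can output a finite element map $\psi$, vanishing on $\partial\Omega$, with $\int f(A+\nabla\psi)\le Qf(A)+\varepsilon$.*

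**Remark 3.3.** The example (1.2) satisfies (H) with $p=2$. Hence, whenever $A$ lies outside the quasiconvex hull of $K$, a finite computation certifies this. The optimal design integrands $\min_i(\sigma_i|B|^2+\ell_i)$, with $\sigma_i>0$ and any finite number of phases, are also covered.

### 3.2. Discrete-time formulation

Both theorems rest on the following estimate. Its hypothesis involves all base points, but only one mesh.

**Theorem 3.4.** *Let $g\in C^1(\mathbb M)$ have a $\Lambda$-Lipschitz gradient. Let $q\ge2$ be an integer and let $N\ge q^{3q^2}$. If $Q_Ng=g$ on $\mathbb M$, then for every $A\in\mathbb M$ and every periodic Lipschitz map $u$,*
$$
\int g(A+\nabla u)\ge g(A)-\frac{C\Lambda}{q}\|\nabla u\|^2. \tag{3.1}
$$
*In particular, $g+C\Lambda q^{-1}|\cdot|^2$ is quasiconvex.*

We will use the Taylor remainder
$$
r(B,W)=g(B+W)-g(B)-Dg(B):W=\int_0^1\big(Dg(B+\tau W)-Dg(B)\big):W\,d\tau .
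$$
It satisfies
$$
\begin{aligned}
|r(B,W)-r(B',W)|&\le2\Lambda|B-B'|\,|W|,\\
|r(B,W)-r(B,W')|&\le\Lambda\big(|W|+|W-W'|\big)|W-W'|.
\end{aligned}\tag{3.2}
$$
Gradients of periodic maps have mean zero, so the hypothesis $Q_Ng=g$ reads
$$
\int r(B,\nabla\varphi)\ge0\qquad\text{for all }B\in\mathbb M,\ \varphi\in S_N. \tag{3.3}
$$

We first bound the cost of one step of a path. The error is quadratic in the fields, which is what will make it summable.

**Lemma 3.5.** *Assume the hypotheses of Theorem 3.4. Let $a\ge1$ be an integer and let $b$ be a smooth periodic $\mathbb M$-valued field. Let $w$ be a trigonometric polynomial whose frequencies satisfy $q^3a\le|\xi|<q^{3q^2}a$. Then*
$$
\int\big[g(b+\nabla w)-g(b)\big]\ge-\frac{C\Lambda}{q}\,\|\nabla w\|\Big(\|\nabla w\|+\frac{\|\nabla b\|}{a}\Big).
$$

*Proof.* By Parseval's identity,
$$
\|w\|\le\frac{\|\nabla w\|}{q^3a},\qquad \|D^2w\|\le2\pi Na\|\nabla w\|. \tag{3.4}
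$$
The integrand in the statement equals $Dg(b):\nabla w+r(b,\nabla w)$. Integration by parts gives
$$
\Big|\int Dg(b):\nabla w\Big|\le C\Lambda\|\nabla b\|\,\|w\|\le\frac{C\Lambda}{q^3a}\|\nabla b\|\,\|\nabla w\|,
$$
so it remains to bound $\int r(b,\nabla w)$ from below.

*A randomly shifted mesh.* Divide space into cubes of side $\ell=1/(qa)$, and let $\Sigma$ be the union of their boundaries. Put
$$
\theta=q^{-2},\qquad h=\ell/N,\qquad \chi(x)=\min\{1,\operatorname{dist}(x,\Sigma)/(\theta\ell)\}.
$$
For $z\in\Omega$ let $w_z=w(\cdot+z)$ and $\psi_z=I_{1/h}(\chi w_z)$. On each cube, $\psi_z$ is a rescaled element of $S_N$.

Fix $x$ in the interior of a simplex, and let $[y,y']$, with $y'=y+he_j$, be its edge in direction $j$. Then
$$
\begin{aligned}
\partial_j\psi_z(x)-\partial_jw_z(x)={}&\chi(y)\Big[\frac{w_z(y')-w_z(y)}{h}-\partial_jw_z(x)\Big]\\
&-(1-\chi(y))\,\partial_jw_z(x)+\frac{\chi(y')-\chi(y)}{h}\,w_z(y').
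\end{aligned}
$$
Take the $L^2$ norm with respect to $z$. The edge lies within $\sqrt d\,h$ of $x$, so the first term contributes at most $\sqrt d\,h\|D^2w\|$. The other two contribute at most $\|\nabla w\|$ and $\|w\|/(\theta\ell)$. They vanish unless $x$ is within $\theta\ell+\sqrt d\,h$ of $\Sigma$. Since $N\ge q^2$, such points $x$ have measure at most $C\theta$. Squaring, integrating in $x$ and using (3.4), we obtain
$$
\int_\Omega\|\nabla\psi_z-\nabla w_z\|^2\,dz\le C\Big(h^2\|D^2w\|^2+\theta\|\nabla w\|^2+\frac{\|w\|^2}{\theta\ell^2}\Big)\le\frac{C}{q^2}\|\nabla w\|^2 .
$$
Choose $z$ for which the integrand is at most its mean. Translating both $b$ and $w$ leaves the statement unchanged, so we may assume $z=0$. Then $\psi=\psi_0$ satisfies $\|\nabla\psi-\nabla w\|\le C\|\nabla w\|/q$.

*Freezing the base point.* Let $\bar b$ be equal, on each cube, to the mean of $b$ over that cube. Poincaré's inequality gives $\|b-\bar b\|\le C\ell\|\nabla b\|$. Applying (3.3) on each cube gives $\int r(\bar b,\nabla\psi)\ge0$. By (3.2) and Cauchy–Schwarz,
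$$
\begin{aligned}
\int r(b,\nabla w)&\ge-2\Lambda\|b-\bar b\|\,\|\nabla w\|-\Lambda\big(\|\nabla w\|+\|\nabla\psi-\nabla w\|\big)\|\nabla\psi-\nabla w\|\\
&\ge-\frac{C\Lambda}{qa}\|\nabla b\|\,\|\nabla w\|-\frac{C\Lambda}{q}\|\nabla w\|^2. \qquad\square
\end{aligned}
$$

We now choose the times at which the path is observed. The offset is selected by averaging, as in the shifting technique of Hochbaum and Maass [15].

*Proof of Theorem 3.4.* By (3.2), both sides of (3.1) are continuous in $H^1$. We may therefore assume that $u$ is a trigonometric polynomial with mean zero. Put $G=q^3$ and $H=q^2$. Replacing $u$ by $G^{-H}u(G^H\cdot)$ changes neither side, so we may also assume that all frequencies of $u$ satisfy $|\xi|\ge G^H$.

For an offset $\varrho\in\{0,\dots,H-1\}$, define $a_k=G^{\varrho+kH}$ for $k\ge0$. Let $u^{\rm gap}$ be the part of $u$ with frequencies in $\bigcup_k\{a_k\le|\xi|<Ga_k\}$. These sets are disjoint for different offsets. We can therefore fix $\varrho$ so that $\|\nabla u^{\rm gap}\|\le\|\nabla u\|/q$. By (3.2),
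$$
\Big|\int g(A+\nabla u)-\int g(A+\nabla u-\nabla u^{\rm gap})\Big|\le\frac{2\Lambda}{q}\|\nabla u\|^2. \tag{3.5}
$$

Since $Ga_0\le G^H$, we have a finite sum $u-u^{\rm gap}=\sum_{k\ge0}w_k$, where $w_k$ has frequencies in $Ga_k\le|\xi|<a_{k+1}$. Define the path
$$
b_k=A+\sum_{j<k}\nabla w_j,\qquad k\ge0.
$$
Its energy is a sum of step costs, and Lemma 3.5 applies to each step with $a=a_k$:
$$
\begin{aligned}
\int g(A+\nabla u-\nabla u^{\rm gap})-g(A)&=\sum_k\int\big[g(b_{k+1})-g(b_k)\big]\\
&\ge-\frac{C\Lambda}{q}\sum_k\Big(\|\nabla w_k\|^2+\frac{\|\nabla b_k\|^2}{a_k^2}\Big).
\end{aligned}
$$
By orthogonality, $\sum_k\|\nabla w_k\|^2\le\|\nabla u\|^2$ and
$$
\sum_k\frac{\|\nabla b_k\|^2}{a_k^2}\le4\pi^2\sum_j\|\nabla w_j\|^2\sum_{k>j}\frac{a_{j+1}^2}{a_k^2}\le C\|\nabla u\|^2 .
$$
Together with (3.5), this proves (3.1). The last claim follows from $\int|A+\nabla u|^2=|A|^2+\|\nabla u\|^2$. $\square$

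## 4. Convergence of the Bellman iteration

For $F\in\mathcal F$, consider the iteration
$$
V_0=F,\qquad V_{j+1}=T_NV_j. \tag{4.1}
$$
The value $V_j(A)$ is the least expected terminal cost of a random path that starts at $A$ and takes $j$ steps, each distributed like the gradient of an element of $P_N$. With simple laminates in place of $P_N$, this would be the iteration of Kohn and Strang [17].

### 4.1. From uniform to quadratic errors

Finitely many iterations give only an approximate fixed point, whereas Theorem 3.4 requires an exact one. The next lemma closes this gap by superposing independent random translates of a small test function.

**Lemma 4.1.** *Let $g\in C^3(\mathbb M)$ satisfy $\|D^3g\|_\infty\le\Lambda_3$ and $T_Ng\ge g-\eta$ on $\mathbb M$. For $s>0$ put $\mu=2\eta/s+\Lambda_3\sqrt s/2$. Then $g_\mu=g+\mu|\cdot|^2$ satisfies $T_Ng_\mu=g_\mu$.*

*Proof.* Fix $A$ and a non-constant $\varphi\in P_N$. Write
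$$
\delta=\|\nabla\varphi\|^2,\qquad \Delta=\int g(A+\nabla\varphi)-g(A).
$$
We must show $\Delta\ge-\mu\delta$. If $\delta>s$, this follows from $\Delta\ge-\eta$. Otherwise let $n=\lfloor s/\delta\rfloor$, so that $s/2\le n\delta\le s$.

Draw $z_1,\dots,z_n$ independently and uniformly from $N^{-1}\mathbb Z^d/\mathbb Z^d$, and put $\Phi=\sum_i\varphi(\cdot+z_i)\in P_N$. For fixed $x$ in the interior of a simplex, the matrices $\zeta_i=\nabla\varphi(x+z_i)$ are independent and identically distributed. The $j$-th column of $\zeta_i$ is the difference quotient along a uniformly random edge in direction $j$. By periodicity $\mathbb E\zeta_i=0$. Moreover $\mathbb E|\zeta_i|^2$ does not depend on $x$, so it equals $\delta$.

Let $\mathcal L_x(B)=\mathbb E\,g(B+\zeta_1)-g(B)$. Then $\int\mathcal L_x(A)\,dx=\Delta$, and
$$
|D\mathcal L_x(B)|=\big|\mathbb E[Dg(B+\zeta_1)-Dg(B)-D^2g(B)\zeta_1]\big|\le\Lambda_3\delta/2 .
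$$
The partial sums satisfy $\mathbb E|\zeta_1+\dots+\zeta_i|\le\sqrt{n\delta}\le\sqrt s$. Hence
$$
\mathbb E\,g(A+\nabla\Phi(x))-g(A)=\sum_{i=0}^{n-1}\mathbb E\,\mathcal L_x(A+\zeta_1+\dots+\zeta_i)\le n\mathcal L_x(A)+\frac{n\delta\Lambda_3\sqrt s}{2}.
$$
Integrate in $x$. The left-hand side becomes at least $-\eta$, because $\Phi\in P_N$. Therefore $\Delta\ge-\eta/n-\delta\Lambda_3\sqrt s/2\ge-\mu\delta$. $\square$

### 4.2. Lipschitz integrands

**Proposition 4.2.** *Let $F\in\mathcal F$, let $q\ge2$ be an integer, and set $N=q^{6q^4}$ and $k=q^7$. For every $A$ and every periodic Lipschitz map $u$, the iteration (4.1) satisfies*
$$
V_k(A)\le\int F(A+\nabla u)+\frac Cq\big(1+\|\nabla u\|^2\big).
$$

*Proof.* The functions $V_j$ belong to $\mathcal F$ and decrease with $j$. Their average $\bar V=k^{-1}\sum_{j<k}V_j$ is therefore 2-Lipschitz, with $V_k\le\bar V\le F$. For all $B\in\mathbb M$ and $\varphi\in P_N$,
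$$
\int\bar V(B+\nabla\varphi)\ge\frac1k\sum_{j<k}V_{j+1}(B)=\bar V(B)-\frac{V_0(B)-V_k(B)}{k}\ge\bar V(B)-\frac2k .
$$
Let $g$ be the convolution of $\bar V$ with a standard mollifier of radius $1/q$. The last inequality is preserved, so $T_Ng\ge g-2/k$. In addition,
$$
|g-\bar V|\le2/q,\qquad \|D^2g\|_\infty\le Cq,\qquad \|D^3g\|_\infty\le Cq^2 .
$$
Lemma 4.1, with $s=q^{-6}$, gives $\mu\le C/q$ such that $T_Ng_\mu=g_\mu$. Hence $Q_Ng_\mu=g_\mu$.

Apply Theorem 3.4 to $g_\mu$, with $\Lambda\le Cq$ and with $q^2$ in place of $q$. This yields $\int g(A+\nabla u)\ge g(A)-Cq^{-1}\|\nabla u\|^2$. The claim follows because $F\ge g-2/q$ and $g\ge V_k-2/q$. $\square$

**Corollary 4.3.** *For each integer $q\ge2$ there is an integer $N_q\le\exp(Cq^{12})$ with the following property. If $F\in\mathcal F$, $u$ is periodic and Lipschitz, and $|A+\nabla u|\le1$ almost everywhere, then*
$$
T_{N_q}F(A)\le\int F(A+\nabla u)+C/q .
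$$

*Proof.* Take $N,k$ as above and $N_q=(q^8N)^k$. Lemma 2.2, with $n=q^8$, gives $T_{N_q}F\le(1+C/q)V_k$. The assumption implies $|A|\le1$ and $\|\nabla u\|\le1$. Thus $V_k(A)\le4$, and Proposition 4.2 applies. $\square$

### 4.3. Back to the general integrand

To pass from $\mathcal F$ to (H), we need near-minimisers with a controlled Lipschitz constant. They are supplied by a higher integrability argument in the manner of Lewis [19], which we give in Appendix B.

**Lemma 4.4.** *There is $\sigma=\sigma(m,d,p,L)>0$ such that, for every $t\ge1$, some periodic Lipschitz map $u$ satisfies*
$$
\|\nabla u\|_\infty\le Ct,\qquad \int f(A+\nabla u)\le Qf(A)+Ct^{-\sigma}.
$$

*Proof of Theorem 3.1.* Let $t\ge2$ and take $u$ from Lemma 4.4. Choose $\lambda=Ct\ge1$ such that $|A+\nabla u|\le\lambda$ almost everywhere. In particular $|A|\le\lambda$. Let $\pi$ be the projection onto the ball of radius $\lambda$ in $\mathbb M$, and define
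$$
F_0(B)=f(\pi B)+\kappa\,|B-\pi B|,\qquad \kappa=C_1\lambda^{p-1}.
$$
The constant $C_1$ is fixed below. It is large enough that $f$ is $\kappa$-Lipschitz on this ball. Then
$$
F(B)=3+\frac{F_0(\lambda B)-f(0)}{\lambda\kappa}
$$
belongs to $\mathcal F$. Indeed it is 2-Lipschitz, and $F(B)-3-(|B|-1)_+$ has modulus at most $\min\{|B|,1\}$.

Apply Corollary 4.3 to $F$, $A/\lambda$ and $u/\lambda$, with $q=\lceil t^{p+\sigma}\rceil$. Since $F_0(A+\nabla u)=f(A+\nabla u)$, we obtain $v\in P_{N_q}$ with
$$
\int F_0(A+\nabla v)\le\int f(A+\nabla u)+C\lambda^p/q\le Qf(A)+Ct^{-\sigma}. \tag{4.2}
$$

*Removing the penalty.* Write $B=A+\nabla v$. Let $\tilde v=v^{3\lambda}$ be given by Lemma 2.1, and let $D=\{\nabla\tilde v\ne\nabla v\}$. Where $|\nabla v|>3\lambda$ we have $|B-\pi B|\ge|\nabla v|/3$. Hence
$$
|D|\le\frac{c_0}{\lambda}\int|B-\pi B| .
$$
Also $|A+\nabla\tilde v|\le(1+3c_0)\lambda$. By (H), the difference $f(A+\nabla\tilde v)-f(\pi B)$ is at most $C\lambda^{p-1}|B-\pi B|$ outside $D$, and at most $C\lambda^p$ on $D$. These constants do not depend on $C_1$. For $C_1$ large enough, we conclude that
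$$
\int f(A+\nabla\tilde v)\le\int F_0(A+\nabla v). \tag{4.3}
$$

*Boundary values.* Normalise $\tilde v(0)=0$, so that $\|\tilde v\|_\infty\le Ct$. For $N\ge q^2N_q$, put
$$
\varphi=I_N\big(\chi\,q^{-1}\tilde v(q\,\cdot)\big),\qquad \chi(x)=\min\{1,q\operatorname{dist}(x,\partial\Omega)\}.
$$
Then $\varphi\in S_N$, and $\|\nabla\varphi\|_\infty\le Ct$ by (1.3). Moreover $\nabla\varphi=(\nabla\tilde v)(q\,\cdot)$ on every simplex of $\mathcal K_N$ that lies both in $\{\chi=1\}$ and in a simplex of $\mathcal K_{qN_q}$. The remaining simplices have total measure at most $C(1/q+qN_q/N)\le C/q$. They change the energy by at most $Ct^p/q$. With (4.2) and (4.3), this gives
$$
\int f(A+\nabla\varphi)\le Qf(A)+Ct^{-\sigma}\qquad\text{whenever }\log N\ge Ct^{12(p+\sigma)}.
$$
For large $N$, choose the largest admissible $t$. This proves the theorem with $\alpha=\sigma/(12(p+\sigma))$. For the remaining bounded range of $N$, take $\varphi=0$ and use $f(A)-Qf(A)\le C$. $\square$

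## 5. Dynamic programming method

Theorem 3.1 already implies that $Qf$ is computable. However, the required mesh has exponentially many nodes, so a direct search takes doubly exponential time. We remove one exponential by restricting how neighbouring cubes interact. The construction combines the hierarchical basis [25] with the idea of simplifying interfaces in Arora's dissection [2].

Fix $\varepsilon\in(0,1)$. By Theorem 3.1, there are integers $J\le C\varepsilon^{-1/\alpha}$ and $1\le\lambda\le CJ$, independent of $f$ and $A$, such that some $\varphi\in S_{2^J}$ satisfies
$$
\|\nabla\varphi\|_\infty\le\lambda,\qquad \int f(A+\nabla\varphi)\le Qf(A)+\varepsilon. \tag{5.1}
$$
Let $M$ be a power of two, to be chosen below. Let $\mathcal A$ be the finite set of $a\in S_{2M}$ whose nodal values have all coordinates in $M^{-2}\mathbb Z\cap[-d\lambda,d\lambda]$. For $c\in\{0,1\}^d$, define the zoom
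$$
Z_c\colon X_{2M}\to X_M,\qquad (Z_cs)(x)=2s\big((x+c)/2\big).
$$
The value functions on $X_M$ are
$$
U_0(s)=\int f(A+\nabla s),\qquad U_{i+1}(s)=\min_{a\in\mathcal A}\;2^{-d}\sum_{c\in\{0,1\}^d}U_i\big(Z_c(s+a)\big). \tag{5.2}
$$

This is backward induction on a layered acyclic graph with vertices $(i,s)$. Choosing $a$ at each vertex and $c$ at random defines a probability measure on its paths. The recursion finds the measure of least expected terminal cost. The average over $c$ is what distinguishes (5.2) from the shortest path recursion of [13].

**Lemma 5.1.** *For a suitable $M\le C(J\lambda)^p/\varepsilon$, we have $Qf(A)\le U_J(0)\le Qf(A)+2\varepsilon$.*

*Proof.* Say that a map is *of level $i$* if, on each dyadic cube $2^{-i}(k+\Omega)\subset\Omega$, it has the form $2^{-i}a(2^ix-k)$ for some $a\in\mathcal A$. The choice of $a$ may depend on the cube. Elements of $\mathcal A$ vanish on $\partial\Omega$, so such a map is continuous, and the choices in different cubes are independent. Induction on $J$ then gives
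$$
U_J(s)=\min\Big\{\int f(A+\nabla s+\nabla\psi)\;:\;\psi=\sum_{i<J}\psi_i,\ \psi_i\text{ of level }i\Big\}. \tag{5.3}
$$
Every such $\psi$ belongs to $S_{2^JM}$, which proves the lower bound.

For the upper bound, decompose the map in (5.1) as $\varphi=\sum_{i<J}\varphi_i$, where
$$
\varphi_0=I_{2M}\varphi,\qquad \varphi_i=I_{2^{i+1}M}\varphi-I_{2^iM}\varphi\quad(i\ge1).
$$
The nodal values of $\varphi_0$ are at most $\lambda$ in modulus. By (1.3), those of $\varphi_i$ are at most $\sqrt d\,\lambda/(2^iM)$ for $i\ge1$.

Define $\psi_i$ by changing the nodal values of $\varphi_i$ on $\mathcal K_{2^{i+1}M}$ in two ways.

1. Set them to zero on the boundaries of the dyadic cubes of side $2^{-i}$. This does nothing if $i=0$. Otherwise it changes the gradient by at most $C\lambda$, on a set of measure at most $d/M$.
2. Round their coordinates towards zero to multiples of $2^{-i}M^{-2}$. This changes the gradient by at most $C/M$.

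Then $\psi_i$ is of level $i$, with $\|\nabla\psi_i\|_\infty\le C\lambda$ and $\|\nabla\psi_i-\nabla\varphi_i\|_1\le C\lambda/M$. For $\psi=\sum_i\psi_i$, assumption (H) gives
$$
\int f(A+\nabla\psi)-\int f(A+\nabla\varphi)\le C(J\lambda)^{p-1}\,\frac{J\lambda}{M}.
$$
Let $M$ be the least power of two for which the right-hand side is at most $\varepsilon$. The upper bound follows from (5.1) and (5.3). $\square$

*Proof of Theorem 3.2.* Evaluate $U_J(0)$ by the recursion (5.2), requesting accuracy $\varepsilon$ from the oracle. Minima and averages do not amplify errors. The computed value is therefore within $3\varepsilon$ of $Qf(A)$. The minimising choices define a map $\psi$ as in (5.3), with energy at most $Qf(A)+4\varepsilon$.

The numbers $J,\lambda,M$ are polynomial in $1/\varepsilon$, and so is
$$
\log|\mathcal A|\le m(2M+1)^d\log(3d\lambda M^2).
$$
The recursion has depth $J$ and branching $2^d|\mathcal A|$, so it makes $\exp(\varepsilon^{-O(1)})$ calls. Each leaf requires $d!\,M^d$ evaluations of $f$.

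Every node of $\mathcal K_{2M}$ is either a node of $\mathcal K_M$ or the midpoint of one of its edges. Because $Z_c$ doubles values, all states therefore have nodal values in $M^{-2}\mathbb Z^m$. These values are bounded by $C2^J\lambda$, so each state takes polynomially many bits. A depth-first evaluation stores only $O(J)$ states, actions and partial sums. Replacing $\varepsilon$ by $\varepsilon/4$ completes the proof. $\square$

## 6. Frank-Wolfe on gradient distributions

With the linear oracle available, we can follow [13] and minimise convex energies. Let $\mathcal G$ be the set of distributions of $A+\nabla u$ for $u\in W^{1,\infty}_0(\Omega;\mathbb R^m)$. This set is convex. To mix two maps, divide $\Omega$ into two slabs of the required volumes and fill each, up to a null set, with disjoint cubes carrying rescaled copies of one map.

Let $f$ satisfy (H), let $h\colon\mathbb M\to\mathbb R^r$ be bounded and Lipschitz, and let $\Psi\colon\mathbb R^r\to\mathbb R$ be convex with Lipschitz gradient. Consider
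$$
E(\nu)=\Psi\Big(\int_{\mathbb M}h\,d\nu\Big)+\int_{\mathbb M}f\,d\nu,\qquad \nu\in\mathcal G .
$$
For example, $\Psi$ may penalise deviations from prescribed statistics of the microstructure.

Start from $\nu_0=\delta_A$. At step $n$, form the integrand
$$
f_n=f+\nabla\Psi\Big(\int_{\mathbb M}h\,d\nu_n\Big)\cdot h .
$$
It satisfies (H) with a constant independent of $n$. Theorem 3.2 therefore provides a finitely supported $\mu_n\in\mathcal G$ with $\int_{\mathbb M}f_n\,d\mu_n\le Qf_n(A)+\varepsilon$. Set $\nu_{n+1}=(1-\gamma_n)\nu_n+\gamma_n\mu_n$, where $\gamma_n=2/(n+2)$.

**Proposition 6.1.** *Let $C_E=\operatorname{Lip}(\nabla\Psi)\operatorname{diam}(h(\mathbb M))^2$. For all $n\ge1$,*
$$
E(\nu_n)\le\inf_{\mathcal G}E+\varepsilon+\frac{2C_E}{n+2}.
$$

*Proof.* This is the usual Frank-Wolfe argument. For any $\nu\in\mathcal G$, the oracle guarantee and convexity give
$$
\int_{\mathbb M}f_n\,d(\mu_n-\nu_n)\le\varepsilon+\int_{\mathbb M}f_n\,d(\nu-\nu_n)\le\varepsilon+E(\nu)-E(\nu_n).
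$$
By smoothness of $\Psi$, the numbers $e_n=E(\nu_n)-\inf_{\mathcal G}E-\varepsilon$ satisfy $e_{n+1}\le(1-\gamma_n)e_n+\gamma_n^2C_E/2$. Since $\gamma_0=1$, induction gives the claim. $\square$

Thus $O(1/\varepsilon)$ runs of the dynamic program minimise $E$ to accuracy $2\varepsilon$.

## 7. Conclusion

We have shown that quasiconvex envelopes can be computed with a guaranteed error, and that finite elements converge at a rate which is uniform over the class (H). The main step was to decouple the scales of a gradient field, so that dynamic programming could be applied to them.

The algorithm is a complexity result rather than a practical method, and we report no experiments. It does not decide whether $Qf=f$ holds exactly. It also does not cover integrands taking the value $+\infty$, such as those enforcing $\det\nabla u>0$. We have not optimised $\alpha$, and we do not know whether a logarithmic rate is necessary in Theorem 3.1.

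## References

1. E. Acerbi, N. Fusco. Semicontinuity problems in the calculus of variations. *Arch. Rational Mech. Anal.* 86, 1984.
2. S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM* 45, 1998.
3. J. M. Ball. Some open problems in elasticity. In *Geometry, Mechanics, and Dynamics*, Springer, 2002.
4. J. M. Ball, R. D. James. Fine phase mixtures as minimizers of energy. *Arch. Rational Mech. Anal.* 100, 1987.
5. S. Bartels. Linear convergence in the approximation of rank-one convex envelopes. *ESAIM: M2AN* 38, 2004.
6. S. Bartels. Reliable and efficient approximation of polyconvex envelopes. *SIAM J. Numer. Anal.* 43, 2005.
7. D. L. Burkholder. Boundary value problems and sharp inequalities for martingale transforms. *Ann. Probab.* 12, 1984.
8. M. Chipot, C. Collins, D. Kinderlehrer. Numerical analysis of oscillations in multiple well problems. *Numer. Math.* 70, 1995.
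9. M. Chipot, S. Müller. Sharp energy estimates for finite element approximations of non-convex problems. In *Variations of Domain and Free-Boundary Problems in Solid Mechanics*, Kluwer, 1999.
10. B. Dacorogna. *Direct Methods in the Calculus of Variations*, 2nd ed. Springer, 2008.
11. L. Diening, C. Kreuzer, E. Süli. Finite element approximation of steady flows of incompressible fluids with implicit power-law-like rheology. *SIAM J. Numer. Anal.* 51, 2013.
12. G. Dolzmann, N. J. Walkington. Estimates for numerical approximations of rank one convex envelopes. *Numer. Math.* 85, 2000.
13. V. Duval, R. Tovey. Dynamical programming for off-the-grid dynamic inverse problems. arXiv:2112.11378, 2021.
14. P. Hajłasz. Sobolev spaces on an arbitrary metric space. *Potential Anal.* 5, 1996.
15. D. S. Hochbaum, W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *J. ACM* 32, 1985.
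16. D. Kinderlehrer, P. Pedregal. Characterizations of Young measures generated by gradients. *Arch. Rational Mech. Anal.* 115, 1991.
17. R. V. Kohn, G. Strang. Optimal design and relaxation of variational problems, I–III. *Comm. Pure Appl. Math.* 39, 1986.
18. J. Kristensen. On the non-locality of quasiconvexity. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 16, 1999.
19. J. L. Lewis. On very weak solutions of certain elliptic systems. *Comm. Partial Differential Equations* 18, 1993.
20. M. Luskin. On the computation of crystalline microstructure. *Acta Numerica* 5, 1996.
21. C. B. Morrey. Quasi-convexity and the lower semicontinuity of multiple integrals. *Pacific J. Math.* 2, 1952.
22. S. Müller. Variational models for microstructure and phase transitions. In *Lecture Notes in Math.* 1713, Springer, 1999.
23. A. Rüland, A. Tribuzio. On the energy scaling behaviour of a singularly perturbed Tartar square. *Arch. Rational Mech. Anal.* 243, 2022.
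24. V. Šverák. Rank-one convexity does not imply quasiconvexity. *Proc. Roy. Soc. Edinburgh Sect. A* 120, 1992.
25. H. Yserentant. On the multi-level splitting of finite element spaces. *Numer. Math.* 49, 1986.
26. K. Zhang. A construction of quasiconvex functions with linear growth at infinity. *Ann. Scuola Norm. Sup. Pisa* 19, 1992.

## Appendix A. Preliminary results

### A.1. Truncation

*Proof of Lemma 2.1.* Extend $u$ periodically, and let $\mathcal M$ be the Hardy–Littlewood maximal function of $|\nabla u|$. Put $Y=\{\mathcal M\le2t\}$. The weak type $(1,1)$ inequality, applied to $|\nabla u|\mathbf 1_{\{|\nabla u|>t\}}$, gives
$$
|\Omega\setminus Y|\le\frac Ct\int_{\{|\nabla u|>t\}}|\nabla u| .
$$
If $Y$ is empty, take $u^t=0$. Otherwise we use the pointwise inequality
$$
|u(x)-u(y)|\le C|x-y|\big(\mathcal M(x)+\mathcal M(y)\big),
$$
which holds at Lebesgue points of a Sobolev map [1, 14], and hence everywhere here. It shows that $u$ is $Ct$-Lipschitz on $Y$.

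If a closed simplex contains $x\in Y$, then it fills a fixed fraction of the ball of radius $\sqrt d/N$ about $x$. Hence $|\nabla u|\le Ct$ on that simplex, and its nodal values differ from $u(x)$ by at most $Ct/N$. Distinct nodes are at least $1/N$ apart. It follows that $u$ is $Ct$-Lipschitz on the set of all nodes of simplices meeting $Y$.

Extend $u$ from this periodic set by McShane's formula, one component at a time. The extension is periodic and $Ct$-Lipschitz. Let $u^t$ be its nodal interpolant. Then $\|\nabla u^t\|_\infty\le Ct$ by (1.3), and $u^t=u$ on every simplex meeting $Y$. $\square$

### A.2. Nesting

*Proof of Lemma 2.2.* We prove that, for every integer $N'\ge1$,
$$
T_{NnN'}F\le(1+C/n)\,T_NT_{N'}F. \tag{A.1}
$$
The lemma then follows by induction, because $T_1F=F$ and $T_N$ is monotone and positively homogeneous.

Write $W=T_{N'}F\in\mathcal F$, and let $\varphi\in P_N$ attain $T_NW(A)$. For a simplex $S\subset\bar\Omega$ of $\mathcal K_N$, put $B_S=A+\nabla\varphi|_S$. Choose $\varphi_S\in P_{N'}$ with mean zero that attains $W(B_S)$. Since $F,W\ge1+|\cdot|$, Poincaré's inequality gives
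$$
\|\varphi_S\|_1+\|\nabla\varphi_S\|_1\le C\,W(B_S).
$$
Set $R=Nn$ and define
$$
\chi_S(x)=\min\{1,R\operatorname{dist}(x,\mathbb R^d\setminus S)\},\qquad \zeta_S=I_{RN'}\big(\chi_S\,R^{-1}\varphi_S(R\,\cdot)\big).
$$
The mesh $\mathcal K_{RN'}$ refines $\mathcal K_N$, so $\zeta_S$ vanishes outside $S$ and on its boundary.

Consider the grid cubes of side $1/R$ that meet $S$. On a cube contained in $\{\chi_S=1\}$, the mean of $F(B_S+\nabla\zeta_S)$ is exactly $W(B_S)$. The other cubes have total volume at most $C|S|/n$. On each of them, the product rule for difference quotients and the equivalence of norms on affine functions show that the mean of $|\nabla\zeta_S|$ is at most $C(\|\nabla\varphi_S\|_1+\|\varphi_S\|_1)$. Since $F\le3+|\cdot|$, the mean of $F(B_S+\nabla\zeta_S)$ there is at most $C\,W(B_S)$. Hence
$$
\int_SF(B_S+\nabla\zeta_S)\le(1+C/n)\,|S|\,W(B_S).
$$
Summing over $S$ shows that $\varphi+\sum_S\zeta_S\in P_{RN'}$ proves (A.1). $\square$

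## Appendix B. Lipschitz near-minimisers

*Proof of Lemma 4.4.* For any $N$, let $v\in P_N$ minimise $\int f(A+\nabla v)$. Comparison with zero gives $\int|\nabla v|^p\le C$. Put
$$
\Theta(t)=\int_{\{|\nabla v|>t\}}|\nabla v|^p .
$$
For $t\ge1$, take $v^t$ from Lemma 2.1 and let $D=\{\nabla v^t\ne\nabla v\}$. By minimality,
$$
\int_Df(A+\nabla v)\le\int_Df(A+\nabla v^t)\le Ct^p|D| .
$$
The set $D$ contains $\{|\nabla v|>c_0t\}$. Coercivity and Lemma 2.1 therefore give
$$
\Theta(c_0t)\le C_2\,t^{p-1}\int_{\{|\nabla v|>t\}}|\nabla v| .
$$
Choose $\tau>c_0$ with $C_2\tau^{1-p}\le1/2$, and split the last integral at $|\nabla v|=\tau t$. This yields
$$
\Theta(\tau t)\le C_2\big(\Theta(t)-\Theta(\tau t)\big)+\tfrac12\Theta(\tau t),
\qquad\text{so}\qquad
\Theta(\tau t)\le\frac{C_2}{C_2+1/2}\,\Theta(t).
$$
Iterating, $\Theta(t)\le Ct^{-\sigma}$ for all $t\ge1$, where $C$ and $\sigma>0$ do not depend on $N$. Since $f\ge-L$,
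$$
\int f(A+\nabla v^t)\le T_Nf(A)+Ct^p|D|\le T_Nf(A)+C\Theta(t)\le Q_Nf(A)+Ct^{-\sigma}.
$$
Finally, $Q_Nf(A)\to Qf(A)$ as $N\to\infty$. Indeed, smooth compactly supported maps are dense in $W^{1,p}_0$, the energy is continuous on that space, and interpolants of a smooth map converge in $W^{1,\infty}$. Choose $N$ with $Q_Nf(A)\le Qf(A)+t^{-\sigma}$, and take $u=v^t$. The size of this $N$ does not enter any constant. $\square$
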